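\documentclass[10pt,letterpaper,conference,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\nm}{\trianglelefteq}

\begin{document}

\title{Quasi-Polynomial Bounds for Approximate Subgroups of Residually Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We carry a level-by-level entropy argument from deterministic interference channels over to the quantitative Helfgott--Lindenstrauss problem. We show that a $K$-approximate subgroup of a residually nilpotent group is covered by $\exp(O(\log^5K))$ cosets of a nilpotent subgroup that has Hirsch length $O(\log K)$ and, modulo a controlled finite normal subgroup, class $O(\log K)$. All constants are absolute. In particular, quasi-polynomial bounds hold in nilpotent groups uniformly in the class. The previous explicit bounds were exponential in a power of $K$ for the number of cosets and polynomial for the class. The order $\log K$ is optimal. As an application, we obtain an improved single-scale criterion for virtual nilpotence.
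\end{abstract}

\section{Introduction}\label{sec:intro}
Finite sets that are almost closed under multiplication are a central object of additive combinatorics and geometric group theory. Their qualitative structure was conjectured by Helfgott and Lindenstrauss and established by Breuillard, Green and Tao \cite{BGT}: a $K$-approximate subgroup is covered by boundedly many cosets of a finite-by-nilpotent subgroup, whose nilpotent quotient can be taken of rank and class $O(\log K)$. The proof uses ultraproducts and gives no explicit number of cosets. Finding good bounds is a main open problem of the area. In abelian groups, quasi-polynomial bounds are due to Sanders \cite{Sanders}, and polynomial bounds are known in important cases \cite{GGMT}. Tointon \cite{TointonPolylog} extended Sanders' bounds to nilpotent groups, with exponents that grow with the class.

{\bf Contributions.}
For nilpotent groups of unrestricted class, the best explicit bounds that we know of are those of \cite{BGTdim} in the torsion-free case and of \cite{TointonRes} for all residually nilpotent groups. Both need $\exp(K^{O(1)})$ cosets and give class $K^{O(1)}$. This leaves open whether bounds of Sanders' type hold independently of the class. We show that they do: $\exp(O(\log^5K))$ cosets and class $O(\log K)$ suffice in every residually nilpotent group. We do not obtain a polynomial number of cosets.

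The method comes from B\"uhler and Wunder \cite[Lemma~1]{BW}. To compare superpositions of two independent signals under a shift, they cut the signals into blocks of levels and, in each block, condition on one signal to expose the other. We let the factors of a subgroup series be the levels, and we measure what this conditioning discards. It discards a constant amount of entropy at every level where some shift neither aligns the signal with itself nor separates it from itself. Hence there are only $O(\log K)$ such levels.

Several other ingredients are borrowed. In abelian groups, the chain rule step is the fibring inequality of \cite{GMT,GGMT}. Lemma~\ref{lem:shift} is related to the fact that very small entropy doubling forces closeness to a coset \cite{TaoEntropy,GMT}. Passing repeatedly to the centralizer of an element deep in a central series is the strategy of \cite{BGTdim,TointonRes}. There, the number of rounds is bounded by $K^{O(1)}$ using an argument of Gleason \cite{Gleason}, and our entropy bound replaces this count. Lemma~\ref{lem:cs} is due to Croot and Sisask \cite{CS} and Sanders \cite{Sanders}.

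{\bf Organization.}
Section~\ref{sec:model} sets up signals and levels in a group. Section~\ref{sec:outer} bounds the number of partially aligned levels. Section~\ref{sec:ach} constructs the nilpotent subgroup and ends with the main theorem. Section~\ref{sec:growth} treats growth of groups, and Section~\ref{sec:concl} lists what remains open.

{\bf Notation.}
Logarithms are natural, and implied constants are absolute. We write $H$ for entropy, $I$ for mutual information, and $\TV\in[0,1]$ for the total variation distance between two laws, or between the laws of two random variables. For subsets of a group, $EE'$ is the product set and $E^n$ the $n$-fold product. Commutators are $[x,y]=x^{-1}y^{-1}xy$ and $[x,y_1,\ldots,y_j]=[[x,y_1,\ldots,y_{j-1}],y_j]$. The lower and upper central series of $C$ are $\gamma_i(C)$ and $Z_i(C)$, with $\gamma_1(C)=C$ and $Z_0(C)=1$. The Hirsch length of a finitely generated nilpotent group is the number of infinite factors in a subnormal series with finite or cyclic factors.

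\section{Group Model}\label{sec:model}
Let $G$ be a group and $K\ge2$. A finite set $A\subseteq G$ is a {\em $K$-approximate subgroup} if $1\in A=A^{-1}$ and $A^2$ is covered by at most $K$ left translates of $A$. Then
\begin{equation}\label{eq:powers}
|A^n|\le K^{n-1}|A|,\qquad n\ge1.
\end{equation}
If $1\in E=E^{-1}$ and $|E^5|\le K|E|$, then $E^2$ is a $K$-approximate subgroup. Indeed, a maximal family of disjoint sets $xE$ with $x\in E^4$ has at most $K$ members, and the corresponding sets $xE^2$ cover $E^4$ (Ruzsa's covering argument).

Fix a $K$-approximate subgroup $A$. A {\em signal} is a random variable $X$ that is uniform on a set $B$ with $A\subseteq B\subseteq A^5$. For a subgroup $N$, the right coset $NX$ plays the role of the signal with its lower levels erased. The normalizer of $N$ acts on the right cosets by the {\em shifts} $Nx\mapsto Ngx$. For $g$ in this normalizer, put
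\begin{equation}
\|g\|_N=\TV(NgX,NX).
\end{equation}
This quantity has the following properties.
\begin{itemize}
\item[P1)] $\|g^{-1}\|_N=\|g\|_N$ and $\|gh\|_N\le\|g\|_N+\|h\|_N$. The value $\|g\|_N$ depends only on $gN$ and is zero on $N$.
\item[P2)] $\|g\|_N\le\TV(gX,X)=|gB\setminus B|/|B|$.
\item[P3)] If $\|g\|_N<1$, then $gN$ contains an element of $A^{10}$.
\end{itemize}
Here P1 holds because permutations preserve $\TV$, and P2 is data processing. For P3, the two laws have a common atom, so $Ngb=Nb'$ for some $b,b'\in B$. Then $b'b^{-1}\in Ng=gN$.

We call $g$ {\em $N$-small} if $\|g\|_N<\frac14$, and {\em $N$-medium} if $\frac14\le\|g\|_N\le\frac34$.

The group $G$ is {\em residually nilpotent} if $\bigcap_i\gamma_i(G)=1$. Examples are nilpotent groups, pro-$p$ groups and free groups. The property passes to subgroups. Every residually nilpotent group $C$ satisfies
\begin{equation}\label{eq:closed}
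\textstyle\bigcap_i\gamma_i(C)Z_k(C)=Z_k(C),\qquad k\ge0.
\end{equation}
Indeed, for $x$ in the intersection, each $[x,c_1,\ldots,c_k]$ with $c_1,\ldots,c_k\in C$ lies in all $\gamma_i(C)$ and is therefore trivial.

For comparison, the result of \cite{TointonRes} is as follows. If $G$ is residually nilpotent, there are subgroups $D\nm C\le G$ such that $D$ lies in a power of $A$ depending only on $K$, the class of $C/D$ is at most $K^6$, and $\exp(K^{O(1)})$ left cosets of $C$ cover $A$. Our proofs do not use this result.

\section{Outer bound on the number of levels}\label{sec:outer}
In this section, $G$ is an arbitrary group and $X$ an arbitrary signal.

\begin{prop}\label{prop:outer}
Let $1=N_0\nm N_1\nm\cdots\nm N_r\le G$, let $g_j\in N_j$, and put $\delta_j=\|g_j\|_{N_{j-1}}$. Then
\begin{equation}\label{eq:outer}
\sum_{j=1}^r\delta_j^2(1-\delta_j)^2\le48\log K.
\end{equation}
In particular, if every $g_j$ is $N_{j-1}$-medium, then $r\le1400\log K$.
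\end{prop}

Each subgroup has to be normal only in the next one, and the factors need not be abelian.

\begin{IEEEproof}
Put $W_j=N_jX$. In each right coset $w$ of $N_j$ that meets $B$, fix a point $\rho_j(w)\in w\cap B$. Define
\[
X_j=X\rho_j(W_j)^{-1}\in N_j\cap A^{10}.
\]
For $j\ge1$, the $j$th {\em level} $U_j$ is the image of $X_j$ in $N_j/N_{j-1}$. Since $W_{j-1}=U_j\rho_j(W_j)$, the pair $(U_j,W_j)$ and the coset $W_{j-1}$ determine each other. Under this correspondence, the shift by $g_j$ fixes $W_j$ and multiplies $U_j$ from the left by $g_j$. Hence
\begin{equation}\label{eq:delta}
\delta_j=\TV\big((g_jU_j,W_j),(U_j,W_j)\big).
\end{equation}
As $W_0$ determines $X$, the chain rule gives
\begin{equation}\label{eq:chain}
H(X|W_r)=\sum_{j=1}^rH(U_j|W_j).
\end{equation}

Let $X'$ be an independent copy of $X$, and mark the variables derived from it by primes. Put
\[
h_j=H\big((X_j')^{-1}X_j\,\big|\,W_j,W_j'\big),
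\]
so that $h_0=0$. The image of $(X_j')^{-1}X_j$ in $N_j/N_{j-1}$ is $Y_j=(U_j')^{-1}U_j$. Therefore
\begin{align*}
h_j&=H(Y_j|W_j,W_j')+H\big((X_j')^{-1}X_j\big|Y_j,W_j,W_j'\big)\\
&\ge H(Y_j|W_j,W_j')+H\big((X_j')^{-1}X_j\big|W_{j-1},W_{j-1}'\big)\\
&=H(Y_j|W_j,W_j')+h_{j-1}.
\end{align*}
For the last step, note that $X_j=X_{j-1}c$ and $X_j'=X_{j-1}'c'$, where $c$ and $c'$ are functions of $W_{j-1}$ and $W_{j-1}'$, respectively. Given these cosets, $(X_j')^{-1}X_j$ is thus a fixed two-sided translate of $(X_{j-1}')^{-1}X_{j-1}$.

By (\ref{eq:delta}) and Lemma~\ref{lem:shift} below,
\[
H(Y_j|W_j,W_j')\ge H(U_j|W_j)+\tfrac12\delta_j^2(1-\delta_j)^2.
\]
Summing over $j$ and using (\ref{eq:chain}), we obtain
\begin{equation}\label{eq:surplus}
\frac12\sum_{j=1}^r\delta_j^2(1-\delta_j)^2\le h_r-H(X|W_r).
\end{equation}
Let $\nu$ be the number of right cosets of $N_r$ that meet $B$. Then $H(X|W_r)\ge\log(|B|/\nu)$ and $h_r\le\log|A^{20}\cap N_r|$. Each of these $\nu$ cosets contains at least $|A^{20}\cap N_r|$ points of $A^{20}B\subseteq A^{25}$. So the right side of (\ref{eq:surplus}) is at most $\log(|A^{25}|/|B|)\le24\log K$, which proves (\ref{eq:outer}).

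A medium element contributes at least $9/256$ to the sum, and $48\cdot256/9<1400$.
\end{IEEEproof}

\begin{lem}\label{lem:shift}
Let $(U,W)$ be a finitely supported random pair with $U$ in a group $Q$, and let $(U',W')$ be an independent copy. For $q\in Q$, put $\delta=\TV((qU,W),(U,W))$. Then
\begin{equation}
H\big((U')^{-1}U\big|W,W'\big)-H(U|W)\ge\tfrac12\delta^2(1-\delta)^2.
\end{equation}
\end{lem}

\begin{IEEEproof}
Denote the left side by $\Delta$, and let $Y=(U')^{-1}U$. Conditioning on one factor exposes the other, so $H(Y|U',W,W')=H(U|W)$. Since $W$ is independent of $(U',W')$,
\[
\Delta=I(U';Y|W,W')=I(U';Y,W|W').
\]
Let $p(u,w)$ be the law of $(U,W)$, and let $P_u$ be the law of $(u^{-1}U,W)$. Put $\bar P_w=\sum_up(u|w)P_u$ and $\tau(u,w)=\TV(P_u,\bar P_w)$. Then $\Delta$ is the $p$-average of the relative entropy of $P_u$ with respect to $\bar P_w$. The inequalities of Pinsker and Jensen give
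\begin{equation}\label{eq:pinsker}
\sum_{u,w}p(u,w)\tau(u,w)\le\sqrt{\Delta/2}.
\end{equation}
Multiplying the first coordinate from the left by $qu$ shows that $\TV(P_u,P_{qu})=\delta$ for every $u$. Hence
\[
\delta\le\tau(u,w)+\tau(qu,w).
\]
Multiply this by $\min\{p(u,w),p(qu,w)\}$ and sum over $u$ and $w$. These weights add up to $1-\delta$, so (\ref{eq:pinsker}) yields $\delta(1-\delta)\le2\sqrt{\Delta/2}$.
\end{IEEEproof}

\section{Achievability}\label{sec:ach}
From now on, $G$ is residually nilpotent. We build a subgroup series from the bottom, in such a way that every round produces a medium element. Proposition~\ref{prop:outer} then limits the number of rounds.

\begin{prop}\label{prop:series}
There are an integer $0\le r\le1400\log K$, a nilpotent subgroup $C\le G$, and normal subgroups
\begin{equation}\label{eq:series}
1=N_0\le F_1\le N_1\le\cdots\le F_r\le N_r\le F_{r+1}=C
\end{equation}
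of $C$ with the following properties.
\begin{enumerate}
\item $F_j\subseteq A^{10}N_{j-1}$ for $1\le j\le r+1$.
\item $N_j=F_j\langle g_j\rangle$ for $1\le j\le r$, where $g_j\in A^{10}$ is central in $C$ modulo $F_j$.
\item $A$ is covered by $\exp(O(\log^5K))$ left cosets of $C$.
\end{enumerate}
\end{prop}

\begin{IEEEproof}
{\bf i) The signal:}
Let $m=\lceil18\log K\rceil$, so that $(5/4)^m>K^4$. Lemma~\ref{lem:cs} below provides $T\subseteq A$ with
\[
|T|\ge|A|/\Lambda,\qquad\Lambda=\exp(O(\log^4K)),
\]
such that $S=T^{-1}T$ satisfies $S^m\subseteq A^4$. The sets $A\subseteq SA\subseteq\cdots\subseteq S^mA$ lie in $A^5$. By (\ref{eq:powers}), some $B=S^iA$ with $i<m$ has $|SB|<\frac54|B|$. Let $X$ be uniform on $B$. By P2, an element of $S$ is $N$-small for every subgroup $N$ that it normalizes.

{\bf ii) The invariants:}
We construct triples $(N_j,C_j,T_j)$ such that
\begin{itemize}
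\item[a)] $N_j\nm C_j\le G$, and $N_j\le Z_k(C_j)$ for some finite $k$;
\item[b)] $C_j$ is generated by its $N_j$-small elements;
\item[c)] $T_j\subseteq T$, $T_j^{-1}T_j\subseteq C_j$, and $|T_j|\ge|T|(\Lambda K^{14})^{-j}$.
\end{itemize}
We start with $(1,\langle S\rangle,T)$. Given the $j$th triple, abbreviate $N=N_j$, $C=C_j$, $Z_i=Z_i(C)$ and $\gamma_i=\gamma_i(C)$. The words small and medium refer to $N$.

Suppose that $N\le M\nm C$ and that $M$ has no medium element. Let $F$ be the set of small elements of $M$. We claim that, for some finite $l$,
\begin{equation}\label{eq:claim}
N\le F\nm C,\qquad F\subseteq A^{10}N,\qquad F\le Z_l.
\end{equation}
Let $x,y\in F$, and let $c\in C$ be small. Then $xy^{-1}$ and $cxc^{-1}$ lie in $M$ and have $\|\cdot\|_N<\frac34$ by P1. They are not medium, so they are small. Thus $F$ is a subgroup containing $N$, and it is normal in $C$ by b). The second assertion is P3. It shows that $F$ meets only finitely many cosets of $Z_k$. By (\ref{eq:closed}), we have $F\cap\gamma_i\le Z_k$ for some $i$. Every commutator $[x,c_1,\ldots,c_i]$ with $x\in F$ and $c_1,\ldots,c_i\in C$ lies in $F\cap\gamma_i$. Hence $F\le Z_{k+i}$, which proves the claim.

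{\bf iii) One round:}
If $C$ has no medium element, we stop. Otherwise, we find a medium $g\in C$ and a subgroup $N\le M\nm C$ without medium elements such that $g$ is central modulo $M$. There are two cases.

If $Z_k$ contains a medium element, let $i$ be least such that $NZ_i$ contains a medium element $g$. Then $i\ge1$, and we take $M=NZ_{i-1}$.

If not, the medium elements lie in finitely many nontrivial cosets of $Z_k$, by P3. By (\ref{eq:closed}), there is a largest $i$ such that $\gamma_iZ_k$ contains a medium element $g$. We take $M=\gamma_{i+1}Z_k$.

By P1 and P3, we may change $g$ within $gN$ so that $g\in A^{10}$. Let $F$ be the subgroup in (\ref{eq:claim}) for this $M$.

Next we find many elements that commute with $g$ modulo $F$. Fix $t_0\in T_j$. For $t\in T_j$, put
\[
c_t=t_0^{-1}t\in C\cap A^2,\qquad z_t=c_tgc_t^{-1}\in gM\cap A^{14}.
\]
The sets $z_tT^{-1}$ have $|T|$ elements each and lie in $A^{15}$, which has at most $\Lambda K^{14}|T|$ elements. So some point $x$ lies in $z_tT^{-1}$ for all $t$ in a set $T_{j+1}\subseteq T_j$ with
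\[
|T_{j+1}|\ge|T_j|/(\Lambda K^{14}).
\]
For $t,t'\in T_{j+1}$, we have $z_t,z_{t'}\in xT$, and therefore
\[
z_t^{-1}z_{t'}\in S\cap M\subseteq F.
\]
This says that $c_t^{-1}c_{t'}=t^{-1}t'$ commutes with $g$ modulo $F$. Put $F_{j+1}=F$, $g_{j+1}=g$ and
\[
N_{j+1}=F\langle g\rangle,\qquad C_{j+1}=\langle N_{j+1},T_{j+1}^{-1}T_{j+1}\rangle\le C.
\]
Then $g$ is central in $C_{j+1}$ modulo $F$, and $F\le Z_l\cap C_{j+1}\le Z_l(C_{j+1})$. So a) holds for the new triple, with $k=l+1$. The displayed generators of $C_{j+1}$ lie in $N_{j+1}$ or in $S$, which gives b). Property c) holds by construction.

{\bf iv) Termination:}
After each round, $N_j\nm N_{j+1}$, and $g_{j+1}\in N_{j+1}$ is $N_j$-medium. By Proposition~\ref{prop:outer}, the process stops after $r\le1400\log K$ rounds. Put $C=C_r$ and apply (\ref{eq:claim}) with $M=C$. By b), the resulting $F$ equals $C$. Hence $C\subseteq A^{10}N_r$, and $C$ is nilpotent.

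For $j\le r$, the groups $F_j$ and $N_j$ lie in $C$ and are normal in $C_j\ge C$, and $g_j$ is central in $C_j$ modulo $F_j$. This proves 1) and 2).

Finally, $t^{-1}T_r\subseteq A^2\cap C$ for $t\in T_r$. So every left coset of $C$ that meets $A$ contains at least $|T_r|$ points of $A^3$. The number of these cosets is at most
\[
|A^3|/|T_r|\le K^2\Lambda(\Lambda K^{14})^r=\exp(O(\log^5K)).
\]
\end{IEEEproof}

The next lemma holds in every group. We include the sampling proof of \cite{CS}, with the choice of exponent from \cite{Sanders}, for completeness.

\begin{lem}\label{lem:cs}
For every integer $m\ge1$, there is $T\subseteq A$ with $(T^{-1}T)^m\subseteq A^4$ and $|T|\ge\exp(-O(m^2\log^2K))|A|$.
\end{lem}

\begin{IEEEproof}
Let $p$ be the least even integer with $2^p\ge2K^2$, and let $k=17m^2p$. Let $\phi$ be the indicator function of $A^2$. For $\mathbf a=(a_1,\ldots,a_k)\in G^k$, put
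\[
f(x)=\frac1{|A|}\sum_{a\in A}\phi(ax),\qquad f_{\mathbf a}(x)=\frac1k\sum_{i=1}^k\phi(a_ix).
\]
Then $f=1$ on $A$. For $\mathbf a\in A^k$, both functions vanish outside $A^3$.

Choose $\mathbf a$ uniformly in $A^k$. By Hoeffding's inequality, $|f_{\mathbf a}(x)-f(x)|$ exceeds $y>0$ with probability at most $2e^{-2ky^2}$. Integration gives
\[
\mathbf E|f_{\mathbf a}(x)-f(x)|^p\le2\,(p/2)!\,(2k)^{-p/2}\le(p/k)^{p/2}.
\]
Sum over $x\in A^3$ and apply Markov's inequality. At least half of all $\mathbf a\in A^k$ then satisfy
\[
\|f_{\mathbf a}-f\|_{\ell^p}\le\eta:=2\sqrt{p/k}\,|A|^{1/p}.
\]
Call these tuples good.

Map each pair of a good $\mathbf a$ and a $t\in A$ to $(a_1t^{-1},\ldots,a_kt^{-1})\in(A^2)^k$. Some $\mathbf b$ has at least $|A|/(2K^k)$ preimages. Their components $t$ are distinct, and we let $T$ be the set of these components. For each preimage, $f_{\mathbf b}(x)=f_{\mathbf a}(t^{-1}x)$. Hence $\|f_{\mathbf b}-f(t^{-1}\cdot)\|_{\ell^p}\le\eta$ for all $t\in T$.

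By translation invariance and the triangle inequality, every $g\in(T^{-1}T)^m$ satisfies
\[
\|f(g\,\cdot)-f\|_{\ell^p}\le2m\eta<|A|^{1/p}.
\]
So $f(gx)\ne0$ for some $x\in A$, which gives $g\in A^4$.
\end{IEEEproof}

In (\ref{eq:series}), finite factors alternate with central cyclic ones. To reach the form of the result in \cite{TointonRes}, we show that one finite normal subgroup suffices to bound the class.

\begin{prop}\label{prop:class}
For $C$ and $r$ as in Proposition~\ref{prop:series}, there is $D\nm C$ such that $C/D$ has class at most $r$ and $D\subseteq A^n$ with $n\le\exp(K^{O(1)})$.
\end{prop}

\begin{IEEEproof}
Let $L=30\cdot2^r\le K^{O(1)}$. We first choose $D$ by Gleason's counting argument. Start with $V_0=1$. As long as possible, choose $V_{i+1}\nm C$ with
\[
V_i\le V_{i+1}\subseteq A^{L+2}V_i,\qquad V_{i+1}\not\subseteq A^2V_i,
\]
and pick $x_{i+1}\in(A^{L+2}\cap V_{i+1})\setminus A^2V_i$. The sets $Ax_i$ are pairwise disjoint and lie in $A^{L+3}$. So the process ends with some $V_s$, where $s\le K^{L+2}$.

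Let $D$ be maximal among the normal subgroups of $C$ with $V_s\le D\subseteq A^2V_s$. Then $D\subseteq A^{(L+2)s+2}$. A normal subgroup $V$ of $C$ with $D\le V\subseteq A^LD$ lies in $A^{L+2}V_s$, hence in $A^2V_s$, and so equals $D$. Writing bars for images in $C/D$, we conclude that the image of $A^L\cap C$ contains no nontrivial normal subgroup of $\bar C$.

Now let $Z_i=Z_i(\bar C)$. We show for $0\le j\le r$ that
\begin{equation}\label{eq:ind}
\bar N_j\le Z_j\quad\Longrightarrow\quad\bar F_{j+1}\le Z_j.
\end{equation}
For $j<r$, the right side implies $\bar N_{j+1}\le Z_{j+1}$ by property 2). Since $\bar N_0=Z_0$, induction then gives $\bar C=\bar F_{r+1}\le Z_r$.

Suppose that (\ref{eq:ind}) fails. A nontrivial normal subgroup of the nilpotent group $\bar C/Z_j$ meets its center nontrivially. So $P=\bar F_{j+1}\cap Z_{j+1}$ contains some $x\notin Z_j$. By properties 1) and 2), the set $A^{10}\cap C$ generates $C$. If $i\ge1$ and $y\notin Z_i$, then some generator $a$ has $[y,\bar a]\notin Z_{i-1}$. Hence there are $a_1,\ldots,a_j\in A^{10}\cap C$ such that the map
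\[
\psi(y)=[y,\bar a_1,\ldots,\bar a_j]
\]
has $\psi(x)\ne1$. For $j=0$, this map is the identity.

Commutation with a fixed element induces homomorphisms $Z_{i+1}/Z_i\to Z_i/Z_{i-1}$. So $\psi$ induces a homomorphism $Z_{j+1}/Z_j\to Z_1$, and $\psi(P)$ is a nontrivial central subgroup of $\bar C$. By property 1), every $y\in P$ is congruent modulo $\bar N_j\le Z_j$ to some $\bar a$ with $a\in A^{10}\cap C$. Then $\psi(y)=\psi(\bar a)$ is the image of a word with $3\cdot2^j-2$ letters from $A^{10}\cap C$. Thus $\psi(P)$ lies in the image of $A^L\cap C$, a contradiction.
\end{IEEEproof}

An example shows that the order $\log K$ cannot be lowered, whatever function of $K$ is allowed as the number of cosets. Let $G=(\mathbb Z[u]/(u^d))\rtimes\mathbb Z$, where $k\in\mathbb Z$ acts as multiplication by $(1+u)^k$. This group is torsion-free and nilpotent, of class $d$ and Hirsch length $d+1$. Let $E$ consist of the elements
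\[
\Big(\sum_{i=0}^{d-1}a_iu^i,\;k\Big),\qquad|a_i|\le n^{2i+2},\quad|k|\le n,
\]
and their inverses. Multiplication by $(1+u)^{k'}$ with $|k'|\le5n$ changes $a_i$ by at most $c_dn^{2i+1}$, where $c_d$ depends only on $d$. For large $n$, it follows that $|E^5|\le6^{d+1}|E|$, so $E^2$ is a $6^{d+1}$-approximate subgroup.

As $n\to\infty$, the set $E^2$ contains word balls of arbitrarily large radius $R$. Such a ball meets more than $R$ cosets of every subgroup of infinite index. So a subgroup that covers $E^2$ with boundedly many cosets has finite index. It is then torsion-free of class $d$ and Hirsch length $d+1$.

The results of this section combine as follows.

\begin{thm}\label{thm:main}
Let $K\ge2$, and let $A$ be a $K$-approximate subgroup of a residually nilpotent group $G$. Then $A$ is covered by $\exp(O(\log^5K))$ left cosets of a nilpotent subgroup $C$ that is generated by $A^{10}\cap C$ and has a series (\ref{eq:series}) as in Proposition~\ref{prop:series}. Moreover:
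\begin{enumerate}
\item The Hirsch length of $C$ is at most $1400\log K$.
\item $C/D$ has class at most $1400\log K$ for some finite $D\nm C$ with $D\subseteq A^n$, $n\le\exp(K^{O(1)})$. If $G$ is torsion-free, then $D=1$.
\item If $G$ has finite exponent $q$, then $|C|\le(qK)^{O(\log K)}|A|$.
\end{enumerate}
The bounds on the Hirsch length and the class are optimal up to a constant factor.
\end{thm}

\begin{IEEEproof}
Only 1) and 3) remain. The factors $F_j/N_{j-1}$ are finite and the $r$ factors $N_j/F_j$ are cyclic, which gives 1). For 3), choose transversals $R_j\subseteq A^{10}$ of $N_{j-1}$ in $F_j$. The products $x_{r+1}\cdots x_1$ with $x_j\in R_j$ are distinct, as one sees by reducing modulo $N_r,N_{r-1},\ldots$ in turn. Hence
\[
|C|\le q^r\prod_{j=1}^{r+1}|R_j|\le q^r|A^{10(r+1)}|\le q^rK^{10r+9}|A|.
\]
\end{IEEEproof}

\section{Growth of groups}\label{sec:growth}
Bounds for approximate subgroups lead to versions of Gromov's theorem that need information at only one scale. For residually nilpotent groups, it is shown in \cite{TointonRes} that growth at most $n^{c\log\log n}$ at a single radius $n$ forces virtual nilpotence. With Theorem~\ref{thm:main}, the standard deduction \cite{BGT,TointonRes} replaces $\log\log n$ by a power of $\log n$.

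\begin{prop}\label{prop:growth}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $G$ be residually nilpotent and generated by a finite set $\Sigma$ with $1\in\Sigma=\Sigma^{-1}$. Suppose that
\begin{equation}
|\Sigma^n|\le n^{c(\log n)^{1/5}}|\Sigma|
\end{equation}
for some $n\ge n_0$. Then $G$ has a nilpotent subgroup of index at most $\sqrt n$ and Hirsch length $O((\log n)^{1/5})$.
\end{prop}

\begin{IEEEproof}
Let $m_i=5^i\lceil\sqrt n\rceil$. For large $n$, at least $\frac14\log n$ indices $i\ge0$ satisfy $m_{i+1}\le n$. So some $m=m_i$ has $|\Sigma^{5m}|\le K|\Sigma^m|$, where $\log K=4c(\log n)^{1/5}$. Once $c$ is fixed, we take $n_0$ so large that $K\ge2$. Then $\Sigma^{2m}$ is a $K$-approximate subgroup.

By Theorem~\ref{thm:main}, the set $\Sigma^{2m}$ meets at most $\exp(O(c^5\log n))$ left cosets of a nilpotent subgroup $C$ of Hirsch length $O(\log K)$. For small enough $c$, this number is at most $\sqrt n$. The number of cosets in $\Sigma^iC$ increases strictly with $i$ until $\Sigma^iC=G$. Since $2m>\sqrt n$, we have $\Sigma^{2m}C=G$.
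\end{IEEEproof}

\section{Conclusions}\label{sec:concl}
We have shown that an approximate subgroup admits only logarithmically many levels with a partially aligned shift. In residually nilpotent groups, this gives a structure theorem with a quasi-polynomial number of cosets and with class and Hirsch length of optimal order, independently of the ambient group.

Two quantitative gaps remain. We do not know whether $K^{O(1)}$ cosets suffice. Also, although each finite factor of (\ref{eq:series}) is represented in $A^{10}$, the single subgroup $D$ is only located in a large power of $A$, whereas the ineffective theorem of \cite{BGT} gives a fixed power. Proposition~\ref{prop:outer} holds in all groups, and the main use of residual nilpotence was to find a medium element with few conjugates. Finding such elements in solvable groups is a natural next step.

\begin{thebibliography}{99}
\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao, ``The structure of approximate groups,'' {\em Publ. Math. IH\'ES}, vol.~116, 2012.
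\bibitem{Sanders} T.~Sanders, ``On the Bogolyubov--Ruzsa lemma,'' {\em Anal. PDE}, vol.~5, 2012.
\bibitem{GGMT} W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, ``On a conjecture of Marton,'' {\em Ann. of Math.}, vol.~201, 2025.
\bibitem{TointonPolylog} M.~C.~H. Tointon, ``Polylogarithmic bounds in the nilpotent Freiman theorem,'' {\em Math. Proc. Cambridge Philos. Soc.}, vol.~170, 2021.
\bibitem{BGTdim} E.~Breuillard, B.~Green, and T.~Tao, ``A nilpotent Freiman dimension lemma,'' {\em European J. Combin.}, vol.~34, 2013.
\bibitem{TointonRes} M.~C.~H. Tointon, ``Approximate subgroups of residually nilpotent groups,'' {\em Math. Ann.}, vol.~374, 2019.
\bibitem{BW} J.~B\"uhler and G.~Wunder, ``The deterministic sum capacity of a multiple access channel interfering with a point to point link,'' arXiv preprint, May 2011.
\bibitem{GMT} B.~Green, F.~Manners, and T.~Tao, ``Sumsets and entropy revisited,'' {\em Random Structures Algorithms}, vol.~66, 2025.
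\bibitem{TaoEntropy} T.~Tao, ``Sumset and inverse sumset theory for Shannon entropy,'' {\em Combin. Probab. Comput.}, vol.~19, 2010.
\bibitem{Gleason} A.~M. Gleason, ``The structure of locally compact groups,'' {\em Duke Math. J.}, vol.~18, 1951.
\bibitem{CS} E.~Croot and O.~Sisask, ``A probabilistic technique for finding almost-periods of convolutions,'' {\em Geom. Funct. Anal.}, vol.~20, 2010.
\end{thebibliography}

\end{document}
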